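\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
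\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Finite covers generate the bounded derived category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a characteristic-free form of Kunz's theorem: every sufficiently large finite extension of a quasi-excellent domain generates its bounded derived category. We also show that an excellent local domain $R$ of equal characteristic zero is regular as soon as $\Tor_i^R(k,R^+)=0$ for one $i\geq 1$, answering a question of Bhatt, Iyengar and Ma.
\end{abstract}
\maketitle

A regular ring is a direct summand of each of its finite extensions. This was Hochster's direct summand conjecture. Bhatt \cite{Bha14} used almost mathematics to treat extensions ramified along a normal crossings divisor, and Andr\'e \cite{And18} proved the general case. The converse is false, since every normal domain containing $\Q$ has the same property. One may therefore ask whether the finite extensions of a domain detect its singularities at all.

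In characteristic $p$ they do. Kunz \cite{Kun69} showed that regularity is equivalent to flatness of Frobenius, and Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite{BILMP} showed that high Frobenius pushforwards of an $F$-finite ring generate its bounded derived category. Our goal is to prove that finite extensions have the latter property in every characteristic. For a domain $R$, let $R^+$ be its integral closure in an algebraic closure of its fraction field. Let $D^b(R)$ be the bounded derived category of finitely generated $R$-modules. An object \emph{generates} $D^b(R)$ if every object is built from it by finitely many shifts, cones and direct summands.

\begin{theorem}
\label{main}
Let $R$ be a quasi-excellent domain. There is a finite extension $R\subset S\subset R^+$ such that $\RG(Y,\cO_Y)$ generates $D^b(R)$ for every proper surjective map $Y\to\Spec(S)$. In particular, $S$ and each of its finite extensions generate $D^b(R)$.
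\end{theorem}

A single finite extension thus determines the regular, complete intersection and Gorenstein loci of $R$ (Corollary \ref{loci}). There is a local version that needs no excellence. We write $K(z;-)$ for the Koszul complex on a sequence $z=z_1,\dots,z_e$, placed in cohomological degrees $-e,\dots,0$.

\begin{theorem}
\label{local}
Let $(R,\fm,k)$ be a noetherian local domain.
\begin{enumerate}
\item There are a finite extension $R\subset S\subset R^+$ and a sequence $z$ in $S$ such that, for every ring $S\subset T\subset R^+$, the residue field $k$ is a direct summand of $K(z;T)$ in $D(R)$. In particular, $R$ is regular if $R^+$ has finite flat or injective dimension over $R$.
\item Assume that $R$ contains $\Q$ and has finite normalisation (for example, that $R$ is an excellent $\Q$-algebra). If $\Tor_i^R(k,R^+)=0$ for one $i\geq1$, or $\Ext^i_R(k,R^+)=0$ for one $i>\dim(R)$, then $R$ is regular.
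\end{enumerate}
\end{theorem}

In residue characteristic $p$, criteria for regularity in terms of $R^+$ are due to Aberbach and Li \cite{AL08} and to Bhatt, Iyengar and Ma \cite{BIM19}, who use Frobenius and perfectoid rings. The $\Tor$ statement in (2) was posed as a question in \cite[end of \S4]{BIM19}. Patankar \cite{Pat22} proved it for graded rings of dimension two, and introduced almost mathematics over $R^+$ into the problem. Asgharzadeh and Patankar \cite{AP26} treated normal toric rings, and list both statements of (2) as open. Regularity criteria that use alterations or blow-ups instead of finite covers appear in \cite{MS20,Lan26}.

The passage from blow-ups to finite covers is the difficult point. In characteristic zero, the trace prevents finite covers of a normal scheme from killing coherent cohomology. In \S\ref{sec:vanishing} we show that they nevertheless \emph{almost} kill it. In \S\ref{sec:local} we deduce Theorem \ref{local}. In \S\ref{sec:global} we prove Theorem \ref{main}; there the derived direct summand theorem of \cite{Bha18} is used to treat all $Y$ at once.

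\section{Almost vanishing on finite flat covers}
\label{sec:vanishing}

In this section $\Lambda$ is a noetherian local ring with maximal ideal $\mathfrak n$ and residue field $\kappa$, and $X$ is a projective $\Lambda$-scheme with an ample line bundle $L$. A \emph{flat cover} is a finite locally free surjection. We omit pullbacks from the notation, and use additive notation when discussing the positivity of $\Q$-line bundles.

\begin{theorem}
\label{vanishing}
Let $N$ be a globally generated line bundle on $X$, and let $i,n\geq1$. There are a flat cover $Y\to X$, a line bundle $H$ on $Y$ with $H^n\simeq L$, and sections $c_1,\dots,c_r$ generating $H$, such that each map
\[ H^i(X,N)\longrightarrow H^i(Y,N)\xrightarrow{\ c_j\ }H^i(Y,N\otimes H) \]
is zero.
\end{theorem}

\begin{remark}
The model for this statement is the work of Roberts, Singh and Srinivas \cite{RSS07}, who used the Albanese map to annihilate $H^1(X,\cO_X)$, for a projective variety in characteristic zero, by sections of small degree. In characteristic $p$, and modulo $p$ in mixed characteristic, finite covers kill such classes outright \cite{Bha12,Bha20}. We use none of these results. Our construction of covers from polynomials with controlled coefficients is in the spirit of \cite{Hei02}, and the idea of establishing positivity on a hypersurface by specialising it comes from \cite{Ott15}.
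\end{remark}

\subsection{Negligible classes}

We use two standard facts.

\smallskip
(F1) \emph{If $\cF$ is coherent, $A$ is ample and $N$ is globally generated, then there is an $a_0$ such that $H^1(X,\cF\otimes A^a\otimes N^j)=0$ for all $a\geq a_0$ and $j\geq0$.} Indeed, a power of $A$ together with $N$ embeds $X$ in a product of two projective spaces. Resolving by sums of line bundles on this product gives the vanishing when $a$ and $j$ are both large. Serre vanishing handles the finitely many remaining $j$.

\smallskip
(F2) \emph{Any line bundle has an $n$-th root on some flat cover, and any ample line bundle is globally generated on some flat cover.} For the first claim, write the bundle as a ratio of very ample ones and pull back along the maps $[x_j]\mapsto[x_j^n]$ of projective spaces. For the second, take generating sections of a power and extract their roots by cyclic covers.

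\begin{definition}
Let $\cE$ be a vector bundle on $X$. A class $\xi\in H^i(X,\cE)$ is \emph{negligible} if, for every rational $\epsilon>0$, there are a flat cover $Y\to X$, a line bundle $H$ on $Y$ with $\epsilon L-H$ ample, and sections $c_j$ generating $H$, such that $c_j\xi=0$ in $H^i(Y,\cE\otimes H)$ for all $j$.
\end{definition}

A class that becomes negligible on a flat cover is negligible. The image of a negligible class under a map of vector bundles, or under the boundary map of a short exact sequence of vector bundles, is negligible. Finitely many negligible classes can be killed by the same data: divide $\epsilon$ by the number of classes, and take the fibre product of the covers, the tensor product of the bundles $H$, and the products of the sections.

Call a vector bundle \emph{filtered} if it is an iterated extension of globally generated line bundles.

\begin{lemma}
\label{devissage}
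Fix $i\geq1$. Suppose that $H^i(X,N)$ consists of negligible classes for all projective $\Lambda$-schemes $X$ and all globally generated line bundles $N$. Then the same is true of $H^i(X,\cE)$ for all filtered $\cE$.
\end{lemma}
\begin{proof}
We induct on the rank. Take an exact sequence $0\to\cE'\to\cE\to N\to0$ with $\cE'$ filtered and $N$ globally generated, and let $\xi\in H^i(X,\cE)$. Choose $Y$, $H$ and $c_j$ killing the image of $\xi$ in $H^i(X,N)$, with $\frac{\epsilon}{2}L-H$ ample. Each $c_j\xi$ comes from $H^i(Y,\cE'\otimes H)$, and $\cE'\otimes H$ is filtered because $H$ is globally generated. By induction, on a further flat cover the classes $c_j\xi$ are killed by sections $c'_l$ generating a line bundle $H'$ with $\frac{\epsilon}{2}L-H'$ ample. The products $c_jc'_l$ generate $H\otimes H'$ and kill $\xi$.
\end{proof}

\subsection{Multisections of a torsor}

Let $N$ be a line bundle and $\eta\in H^1(X,N)$. Form the corresponding extension
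\[ 0\to\cO_X\xrightarrow{\ U\ }\cV_\eta\to N^{-1}\to0. \]
Put $\P_\eta=\Proj(\Sym\cV_\eta)$ and $M=\cO_{\P_\eta}(1)$, so that $U$ is a section of $M$. The class $\eta$ dies in $H^1(X,\cV_\eta\otimes N)$, which means that
\begin{equation}
\label{kill}
U\eta=0\quad\text{in }H^1(\P_\eta,N\otimes M).
\end{equation}
We shall look for hypersurfaces in $\P_\eta$, finite over $X$, on which $M$ is small compared with $L$.

A \emph{form of degree $m\geq1$ led by} a line bundle $A$ is a section $F$ of $\Sym^m\cV_\eta\otimes N^m\otimes A$. This bundle is filtered by the powers of $U$, with graded pieces $A\otimes N^j$ for $0\leq j\leq m$. The image of $F$ in the top quotient $A$ is its \emph{leading coefficient}. A form defines a closed subscheme $V(F)\subset\P_\eta$. The zeros of $U$ on $V(F)$ lie over the zeros of the leading coefficient. If $V(F)$ contains no fibre of $\P_\eta\to X$, then it is a flat cover of $X$.

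When $\eta=0$, a splitting gives a section $T$ of $M\otimes N$ having no common zero with $U$, and a form is an expression
\[ F=\sum_{j=0}^m s_jT^{m-j}U^j,\qquad s_j\in H^0(X,A\otimes N^j), \]
with leading coefficient $s_0$. We treat this case first.

\begin{lemma}
\label{split}
Let $Z$ be projective over a field, with line bundles $A$ ample and $N$ globally generated, and take $\eta=0$. Let $\Sigma\subset Z$ be a finite set of closed points and let $b\geq1$. There is a form $F$, led by a positive power of $A$, whose leading coefficient has no zero in $\Sigma$, and such that $A-bM$ is nef on $V(F)$.
\end{lemma}
\begin{proof}
We induct on $\dim(Z)$, starting from the empty scheme. For a given $Z$ it suffices to treat $b=1$, for all $N$. Indeed, $(T^b,U^b)$ defines a finite map from the $\P^1$-bundle attached to $N$ to the one attached to $N^b$. This map pulls $M$ back to $M^b$, and pulls a form back to a form with the same leading coefficient.

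Choose $s\in H^0(Z,A^{e_0})$, with $e_0\geq1$, vanishing neither at a point of $\Sigma$ nor at a generic point of $Z$. Its zero scheme $Z'$ has smaller dimension. The bundle $A'=A\otimes N$ is ample. Choose $b'$ with $b'A-A'$ ample. By induction there is a form $G$ on $Z'$, led by some $(A')^e$, such that $A'-b'M$ is nef on $V(G)$. Since
\[ b'(A-M)=(b'A-A')+(A'-b'M), \]
the class $A-M$ is nef on $V(G)$.

The coefficients of $G$ are sections of the bundles $A^e\otimes N^{e+j}$ on $Z'$. Replace $G$ by a suitable high power. We may then assume that $e_0$ divides $e$ and, by (F1) for the ideal sheaf of $Z'$, that all these coefficients lift to $Z$. Let $\widetilde G$ be a lift, let $m$ be its degree, and put
\[ F=s^{e/e_0}\,T^{m+e}+U^e\,\widetilde G. \]
This is a form led by $A^e$, and its leading coefficient has no zero in $\Sigma$.

On $V(F)$, the expressions $s^{e/e_0}/U^e$ (where $U\neq0$) and $-\widetilde G/T^{m+e}$ (where $T\neq0$) glue to a section $\sigma$ of $A^e\otimes M^{-e}$. At a zero of $\sigma$, the equation $F=0$ forces both $s$ and $\widetilde G$ to vanish. So the zeros of $\sigma$ lie in $V(G)$. Let $C\subset V(F)$ be an integral curve. Either $\sigma$ does not vanish identically on $C$, or $C\subset V(G)$. In both cases $(A-M)\cdot C\geq0$.
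\end{proof}

The bundle $\P_\eta$ does not change when $\eta$ is multiplied by a unit, so it is a deformation of the split bundle. We now carry the hypersurface of Lemma \ref{split} along this deformation.

\begin{proposition}
\label{degreeone}
If $N$ is globally generated, every $\eta\in H^1(X,N)$ is negligible.
\end{proposition}
\begin{proof}
Fix $\epsilon>0$ and an integer $b>1/\epsilon$. Let $Z$ be the closed fibre of $X$, and let $x\in Z$ be a closed point. We first construct a flat cover $Y_x\to X$, a line bundle $M$ on it and a section $U$ of $M$, such that
\begin{equation}
\label{goal}
U\eta=0,\qquad L-bM\text{ is ample},\qquad U\text{ has no zero over }x.
\end{equation}

By Lemma \ref{split}, there is a form $F_0$ on $Z$ for the zero class, led by some $L^e$, with leading coefficient nonzero at $x$, such that $L-2bM$ is nef on $V(F_0)$. As $L-2bM$ has negative degree on the fibres of the $\P^1$-bundle, $V(F_0)$ is finite over $Z$. Hence $L$ is ample on $V(F_0)$, and so is $L-bM=\frac12L+\frac12(L-2bM)$. Replacing $F_0$ by a power, we may assume by (F1) that
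\[ H^1(X,\mathfrak n\cO_X\otimes L^e\otimes N^j)=0,\qquad H^1(X,L^e\otimes N^j)=0\qquad\text{for all }j\geq0. \]
By the first vanishing, $F_0$ lifts to a form on $X$ for the zero class. Let $m$ be its degree.

Now consider the class $t\eta$ on $X_{\Lambda[t]}$ and the bundle $\cF=\Sym^m\cV_{t\eta}\otimes N^m\otimes L^e$. By the second vanishing and the filtration of $\cF$, we have $H^1(X_{\Lambda[t]},\cF)=0$. Every section of $\cF/t\cF$ therefore lifts to $\cF$. We obtain a form $F$ for $t\eta$ such that $W=V(F)$ is projective over $\Lambda[t]$, with fibre $V(F_0)$ over the point $(\mathfrak n,t)$.

Ampleness on a fibre is an open condition \cite[4.7.1]{EGA3}. So $L-bM$ is ample on the fibres of $W$ over all but finitely many closed points of $\A^1_\kappa$. The leading coefficient of $F$ restricts on $\{x\}\times\A^1_\kappa$ to a nonzero polynomial in $t$, whose zeros lie over finitely many closed points of $\A^1_\kappa$. Choose a closed point outside these two finite sets and different from the origin. Lift its monic equation to a monic $h\in\Lambda[t]$, and put $\Lambda'=\Lambda[t]/(h)$. This is a finite free local $\Lambda$-algebra in which $t$ is a unit.

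Set $Y_x=W\otimes_{\Lambda[t]}\Lambda'$. The class $L-bM$ is ample on the closed fibre of $Y_x$, hence on $Y_x$. In particular $Y_x$ contains no fibre of the $\P^1$-bundle, so it is a flat cover of $X_{\Lambda'}$, and thus of $X$. By \eqref{kill} we have $Ut\eta=0$, so $U\eta=0$. The leading coefficient has no zero over $x$. This proves \eqref{goal}.

The image in $X$ of the zero locus of $U$ is closed and misses $x$. Every nonempty closed subset of $X$ contains a closed point of $Z$. So finitely many of these images have empty intersection. On the fibre product of the corresponding covers we get sections $U_a$ of line bundles $M_a$, without common zero, such that $U_a\eta=0$ and $L-bM_a$ is ample. By (F2), after a further flat cover we have $L\simeq H^b$, and each of the ample bundles $H\otimes M_a^{-1}$ is generated by sections $c_{al}$. The products $U_ac_{al}$ generate $H$ and kill $\eta$, and $\epsilon L-H=(\epsilon-\frac1b)L$ is ample.
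\end{proof}

\subsection{Higher cohomology}

To shift degrees we need an embedding of $N$ in a bundle without $H^i$ whose cokernel is filtered. It becomes available once an ample bundle is written as a product of pencils.

\begin{proof}[Proof of Theorem \ref{vanishing}]
We show by induction on $i$, for all $X$ and $N$, that every class in $H^i(X,N)$ is negligible. The case $i=1$ is Proposition \ref{degreeone}, so let $i\geq2$.

Embed $X$ in some $\P^d_\Lambda$. Multiplication of binary linear forms defines a flat cover $(\P^1_\Lambda)^d\to\P^d_\Lambda$ that pulls $\cO(1)$ back to $\cO(1,\dots,1)$. After base change along it, $X$ carries line bundles $L_1,\dots,L_d$, each generated by two sections, whose tensor product is ample. Replacing the $L_j$ and their sections by a common high power, we may assume that $H^i(X,N\otimes L_1\otimes\dots\otimes L_d)=0$. Each pair of sections gives a Koszul sequence
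\[ 0\to\cO_X\to L_j\oplus L_j\to L_j^{2}\to0. \]
Put $\mathcal C=N\otimes\bigotimes_j(L_j\oplus L_j)$. Then $H^i(X,\mathcal C)=0$. Moreover, $\mathcal C$ has a filtration with graded pieces $N\otimes\bigotimes_{j\in J}L_j^2$, indexed by the subsets $J\subset\{1,\dots,d\}$, whose first step is $N$. Thus $\mathcal C/N$ is filtered, and the boundary map
\[ H^{i-1}(X,\mathcal C/N)\to H^i(X,N) \]
is surjective. Its source consists of negligible classes by induction and Lemma \ref{devissage}. This completes the induction.

Finally, $H^i(X,N)$ is a finitely generated $\Lambda$-module. So it is killed, on one flat cover, by sections generating a line bundle $H_0$ with $\frac1nL-H_0$ ample. By (F2) we may assume that $L\simeq H^n$ and that $H\otimes H_0^{-1}$ is globally generated. Multiplying the two generating sets gives the required sections of $H$.
\end{proof}

\section{Proof of Theorem \ref{local}}
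\label{sec:local}

Let $(R,\fm,k)$ be a noetherian local domain. Theorem \ref{local} is trivial for fields, so we assume $\fm\neq0$. Fix a real-valued valuation $v$ on $\Frac(R^+)$ that is nonnegative on $R$ and positive on $\fm$, and let $V\supset R^+$ be its valuation ring. Such a $v$ exists because $R$ is dominated by a discrete valuation ring. As in \cite{RSS07}, call an $R^+$-module \emph{almost zero} if each of its elements is killed by elements of $R^+$ of arbitrarily small valuation. Almost zero modules are closed under subquotients and extensions.

Choose generators $y_1,\dots,y_e$ of $\fm$ and elements $z_j\in R^+$ with $z_j^e=y_j$. Let $\fa$ be the ideal of $R[z]$ generated by the $z_j$, and put $v(\fa)=\min_jv(z_j)>0$. Let $X$ be the blow-up of $\fa$, and $X^+$ its normalisation in $\Frac(R^+)$. By the valuative criterion, the generic point extends to a map $\Spec(V)\to X^+$.

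\begin{lemma}
\label{almostzero}
We have $H^0(X^+,\cO)=R^+$, and $H^i(X^+,\cO)$ is almost zero for $i>0$.
\end{lemma}
\begin{proof}
Write $X^+$ as a filtered limit of integral schemes $X_\lambda$, finite and surjective over $X$. Cohomology commutes with this limit. Each $H^0(X_\lambda,\cO)$ is finite over $R$, which gives the first claim.

Let $\xi\in H^i(X_\lambda,\cO)$ with $i>0$, and let $n\geq1$. Apply Theorem \ref{vanishing} over $\Lambda=R$, with $N=\cO$ and the ample bundle $L=\fa\cO_{X_\lambda}$, to get $Y$, $H$ and the $c_j$. The inclusion $L\to\cO$ is a section of $H^{-n}$. After a cyclic cover it is the $n$-th power of a map $\iota:H\to\cO_Y$. The functions $\iota(c_j)$ kill $\xi$, and they generate an ideal sheaf whose $n$-th power is $\fa\cO_Y$.

The map $X^+\to X_\lambda$ factors through $Y$, because $X^+$ is normal with algebraically closed function field. So the $\iota(c_j)$ give elements of $R^+$ that kill $\xi$ on $X^+$. Pulling back to $\Spec(V)$ shows that one of them has valuation $v(\fa)/n$.
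\end{proof}

The next proposition is the key to both main theorems. Its first step is the Koszul complex argument used for Brian\c{c}on--Skoda theorems in \cite{LT81,MMRS}. Its conclusion plays the role of the splitting of Koszul complexes under contracting endomorphisms in \cite{AIM06,BILMP}.

\begin{proposition}
\label{key}
There are a finite extension $R[z]\subset S\subset R^+$ and a morphism $\alpha:k\to K(z;S)$ in $D(R)$ such that the composite
\[ k\xrightarrow{\ \alpha\ }K(z;S)\to S/\fa S\to V/\fa V \]
is nonzero.
\end{proposition}
\begin{proof}
Put $L=\fa\cO_X\subset\cO_X$. The complex $K(z;\cO_X)$ has the term $\bigwedge^a\cO_X^e$ in degree $-a$. The subsheaves $L^{e-a}\cdot\bigwedge^a\cO_X^e$ form a subcomplex. This subcomplex is exact, being a twist of the Koszul complex of the generating sections $z_j$ of the line bundle $L$. Hence $K(z;\cO_X)$ is quasi-isomorphic to the quotient complex, whose last term is $\cO_X/L^e$. Since $y_j=z_j^e$, the ideal $\fm$ kills $\cO_X/L^e$. We obtain a morphism
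\[ u:k\to H^0(X,\cO_X/L^e)\to K(z;\RG(X,\cO_X))\to K(z;\cG),\qquad \cG:=\RG(X^+,\cO), \]
in $D(R)$, whose composite with $R\to k$ is the unit map $R\to K(z;\cG)$.

Let $C\in D(R^+)$ be the cone of $R^+\to\cG$. It is bounded, since $X^+$ is covered by $e$ affine opens, and its cohomology is almost zero by Lemma \ref{almostzero}. Resolve $k$ by finite free $R$-modules. We see that the $R^+$-module $\Hom_{D(R)}(k,K(z;C))$ is a finite iterated extension of subquotients of finite sums of cohomology modules of $C$. So it is almost zero. The image of $u$ in this module is therefore killed by some $c\in R^+$ with $v(c)<v(\fa)$. Then $cu$ lifts to a morphism $\alpha:k\to K(z;R^+)$.

The map $\Spec(V)\to X^+$ gives a morphism $\cG\to V$ extending the inclusion of $R^+$. The composite $k\to K(z;R^+)\to K(z;\cG)\to V/\fa V$ sends $1$ to $c$, which is nonzero in $V/\fa V$. Finally, $\Hom_{D(R)}(k,K(z;-))$ commutes with filtered colimits of modules, so $\alpha$ comes from a finite extension $S$.
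\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $S$ and $\alpha$ as in Proposition \ref{key}. The module $V/\fa V$ is a $k$-vector space, so the nonzero map $k\to V/\fa V$ has an $R$-linear retraction. This map factors through $K(z;T)$ whenever $S\subset T\subset R^+$. Hence $k$ is a direct summand of $K(z;T)$. As $K(z;T)$ is a finite iterated extension of shifts of $T$, finiteness of the flat or injective dimension of $T$ passes to $k$, and forces $R$ to be regular. This proves (1).

For (2), let $T$ be the normalisation of $S$. It is finite over $R$, because $R$ has finite normalisation and $\Frac(S)/\Frac(R)$ is separable. The normalised trace makes $T$ a direct summand of $R^+$. If $\Tor_i^R(k,R^+)=0$, then $\Tor_i^R(k,T)=0$, so $T$ has finite projective dimension. If $\Ext^i_R(k,R^+)=0$ with $i>\dim(R)$, then $\Ext^i_R(k,T)=0$. The Bass numbers of a finitely generated module are nonzero in every degree between its depth and its injective dimension \cite{Rob76}, so $T$ has finite injective dimension. In both cases $R$ is regular, by the previous paragraph.
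\end{proof}

\begin{remark}
It is even enough for regularity that $\Tor_j^R(k,R^+)$ be almost zero for all large $j$. Indeed, $\Tor_j^R(k,K(z;R^+))$ is then almost zero for large $j$. So the finite-dimensional image of $\Tor_j^R(k,\alpha)$ is killed by some $c'$ with $v(cc')<v(\fa)$, where $c$ is as in the proof of Proposition \ref{key}. The morphism $c'\alpha$ is still a split injection, and therefore $\Tor_j^R(k,k)=0$.
\end{remark}

\section{Proof of Theorem \ref{main}}
\label{sec:global}

Now let $R$ be a quasi-excellent domain. We use that finite type $R$-domains have open regular locus and finite integral closure in finite extensions of their fraction fields. For objects of $D(R)$, write $\thick(-)$ for the smallest triangulated subcategory that contains them and is closed under direct summands.

Theorem \ref{local} applies at each prime, but the extension it produces depends on the prime. We need a splitting that holds on a dense open subset of each stratum, independently of $Y$. This is provided by the derived direct summand theorem \cite[Theorem 1.2]{Bha18}: \emph{if $B$ is a regular noetherian ring and $W\to\Spec(B)$ is proper and surjective, then $B\to\RG(W,\cO_W)$ splits in $D(B)$.}

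\begin{proposition}
\label{generic}
Let $\fp\subset R$ be a prime. There are an element $f\in R\setminus\fp$ and a finite extension $R\subset S\subset R^+$ with the following property. For every proper surjective $Y\to\Spec(S)$, multiplication by some power of $f$ on $R/\fp$ factors in $D(R)$ through an object of $\thick(\RG(Y,\cO_Y))$.
\end{proposition}
\begin{proof}
We first find $S$, a sequence $z$ in $S$ with $\fp\subset(z)$, a regular $S$-algebra $B$ of finite type, and a morphism $\alpha:R/\fp\to K(z;S)$ in $D(R)$, such that the image $c$ of $1$ under
\[ R/\fp\xrightarrow{\ \alpha\ }K(z;S)\to B/(z)B \]
is nonzero after localising at $\fp$. If $\fp=0$, take $S=R$, the empty sequence, $\alpha=\mathrm{id}$, and a regular localisation $B=R_g$ with $g\neq0$.

Suppose $\fp\neq0$. Choose generators $y_1,\dots,y_e$ of $\fp$ and $z_j\in R^+$ with $z_j^e=y_j$. On the normalised blow-up of $(z)\subset R[z]$, the Cartier divisor defined by $(z)$ maps onto $V(\fp)$. One of its components dominates $V(\fp)$. The local ring at the generic point of this component is a discrete valuation ring, essentially of finite type over $R$, that dominates $R_\fp$. Extend its valuation to $\Frac(R^+)$, with valuation ring $V$.

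Apply Proposition \ref{key} to $R_\fp$. The finite extension that it gives lies in $S_\fp$ for some finite extension $R[z]\subset S\subset R^+$. Since $\Hom$ in $D^b(R)$ commutes with localisation, and elements of $R\setminus\fp$ are units in $V$, we can clear denominators. We get $\alpha:R/\fp\to K(z;S)$ whose composite to $V/(z)V$ is nonzero.

The ring $V\cap\Frac(S)$ is again a discrete valuation ring essentially of finite type over $R$. It is therefore a localisation of a finite type $S$-algebra $B\subset V$, which we may take to be regular after inverting an element. The image of $c$ in the $R_\fp$-module $V/(z)V$ is nonzero, so $c$ is nonzero at $\fp$, as required.

Now $\overline B=B/(z)B$ is of finite type over $R/\fp$. By generic freeness there is $f\notin\fp$ such that $\overline B_f$ is free over $(R/\fp)_f$. Some coordinate of $c$ is nonzero. Inverting it as well, we obtain a linear map $\lambda:\overline B_f\to(R/\fp)_f$ with $\lambda(c)=1$. Note that $f$ has been chosen without reference to $Y$.

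Let $Y\to\Spec(S)$ be proper and surjective, and put $T=\RG(Y,\cO_Y)$. The base change $Y_B\to\Spec(B)$ is proper and surjective. The derived direct summand theorem gives a morphism $T\to\RG(Y_B,\cO)\to B$ in $D(S)$ whose composite with $S\to T$ is the structure map of $B$. Consider
\[ R/\fp\xrightarrow{\ \alpha\ }K(z;S)\to K(z;T)\to K(z;B)\to\overline B. \]
After inverting $f$ and composing with $\lambda$, this is the identity of $(R/\fp)_f$. Both $R/\fp$ and $K(z;T)$ lie in $D^b(R)$. Clearing denominators, we see that a power of $f$ on $R/\fp$ factors through $K(z;T)$, which lies in $\thick(T)$.
\end{proof}

The remaining d\'evissage rests on a standard observation.

\begin{lemma}
\label{factor}
If an endomorphism $g$ of $M\in D(R)$ factors through an object $E$, then $M$ belongs to $\thick(E,\cone(g))$.
\end{lemma}
\begin{proof}
Write $g=\beta\alpha$ with $\alpha:M\to E$, and let $G$ be the cone of $(g,\alpha):M\to M\oplus E$. There is an exact triangle $E\to G\to\cone(g)$. The automorphism $(m,x)\mapsto(m-\beta x,x)$ of $M\oplus E$ carries $(g,\alpha)$ to $(0,\alpha)$, so $G\simeq M\oplus\cone(\alpha)$.
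\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Say that a finite extension $R\subset S\subset R^+$ \emph{serves} an ideal $I\subset R$ if, for every proper surjective $Y\to\Spec(S)$, the category $\thick(\RG(Y,\cO_Y))$ contains all finitely generated $R/I$-modules. If $S$ serves $I$, so does any larger finite extension. If $S$ serves $I_1$ and $I_2$, then it serves $I_1I_2$. It is enough to show that every ideal, and in particular the zero ideal, is served by some $S$.

Suppose not, and let $\fp$ be maximal among the ideals that are not served. It is a proper ideal, and it is prime by the remark on products. Take $f$ and $S$ as in Proposition \ref{generic}. Replacing $f$ by a multiple outside $\fp$, we may assume that $(R/\fp)_f$ is regular. By maximality, after enlarging $S$ we may assume that it serves $\fp+(f)$, and hence all powers of this ideal.

Let $Y\to\Spec(S)$ be proper and surjective, and put $\mathcal T=\thick(\RG(Y,\cO_Y))$. For a finitely generated $R/\fp$-module $M$, the cohomology of the cone of $f^a$ on $M$ is killed by a power of $\fp+(f)$. So this cone lies in $\mathcal T$. Proposition \ref{generic} and Lemma \ref{factor} now give $R/\fp\in\mathcal T$.

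Let $M$ be any finitely generated $R/\fp$-module. Since $(R/\fp)_f$ is regular, a sufficiently high syzygy $\Omega$ of $M$ over $R/\fp$ becomes projective after inverting $f$. Some power of $f$ on $\Omega$ then factors through a finite free $R/\fp$-module. By Lemma \ref{factor} we have $\Omega\in\mathcal T$, and hence $M\in\mathcal T$. Thus $S$ serves $\fp$, a contradiction.
\end{proof}

\begin{corollary}
\label{loci}
Let $R$ and $S$ be as in Theorem \ref{main}, let $T$ be any finite extension of $S$, and let $\fp\subset R$ be a prime. Regard $T_\fp$ as an $R_\fp$-module.
\begin{enumerate}
\item $R_\fp$ is regular if and only if $T_\fp$ has finite projective dimension.
\item $R_\fp$ is a complete intersection if and only if the Betti numbers of $T_\fp$ are bounded by a polynomial.
\item $R_\fp$ is Gorenstein if and only if $T_\fp$ has finite G-dimension.
\end{enumerate}
\end{corollary}
\begin{proof}
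Each condition on $T_\fp$ defines a triangulated subcategory of $D^b(R_\fp)$ closed under direct summands. By Theorem \ref{main}, the condition holds for $T_\fp$ if and only if it holds for all finitely generated $R_\fp$-modules. That this characterises the stated class of rings is due to Auslander--Buchsbaum and Serre in (1), to Gulliksen \cite{Gul80} in (2), and to Auslander and Bridger \cite{AB69} in (3).
\end{proof}

\begin{remark}
When $R$ has finite dimension, $D^b(R)$ has a strong generator by \cite{Aok21}. Each generator in Theorem \ref{main} is then strong as well: it builds every object with a bounded number of cones. Our argument gives no effective bound for this number, nor for the degree of $S$.
\end{remark}

\end{document}
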